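\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{example*}{Example}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Random high-dimensional expanders of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

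\begin{abstract}
We construct, in every dimension, a random model of simplicial complexes of bounded degree which are expanders with high probability. Almost every complex in the model has a uniform spectral gap for each of its Hodge Laplacians, is a coboundary expander over $\F_2$ and over $\R$, and has Gromov's topological overlap property. Bounded-degree complexes with these properties were previously obtained from buildings and coset geometries, while in the known random models the degrees grow with the number of vertices. Our complexes are assembled from the Feistel maps $x_i\mapsto x_i+f(x_j)$, where the $f$ are uniformly random functions. The proof uses only union bounds and elementary homological algebra.
\end{abstract}

\section{Introduction}

The simplest way to obtain an expander graph is to choose one at random:

\begin{thm*}[\cite{Pin73,Bol88}]
For every $k\geq3$ there is $\eta>0$ such that in a random $k$-regular graph, with probability tending to one, at least $\eta|B|$ edges leave every set $B$ of at most half of the vertices.
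\end{thm*}

Such a graph also has a spectral gap, and under any continuous map to the line some point is covered by a fixed proportion of its edges. For a finite simplicial complex $X$ of dimension $d$ these three properties lead to different notions of expansion. Let $0\leq k<d$, write $\delta$ for the coboundary operator, and regard the constant functions as the coboundaries of degree $0$.
\begin{itemize}
\item The \emph{spectral gap} $\lambda_k(X)$ is the smallest nontrivial eigenvalue of the upper Hodge Laplacian $\delta^*\delta$, that is, its smallest eigenvalue on the real $k$-cochains which are orthogonal to the coboundaries.
\item The \emph{coboundary expansion} $h^k(X;G)$ over an abelian group $G$ is the largest $\eta$ such that every $G$-valued $k$-cochain $c$ differs from some coboundary on at most $|\supp\delta c|/\eta$ cells \cite{LM06,Gro10}.
\item The \emph{topological overlap} of $X$ is the largest $\eta$ such that for every continuous map $X\to\R^d$, some point lies in the images of at least an $\eta$-fraction of the $d$-cells \cite{Gro10}.
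\end{itemize}
A family of complexes has \emph{bounded degree} if the number of cells containing a vertex is bounded.

For $d\geq2$, the known bounded-degree families with any of these properties come from algebra. Spectral gaps are obtained by Garland's method \cite{Gar73}, applied to quotients of Bruhat--Tits buildings \cite{LSV05} or to coset geometries \cite{KO18}. Topological expanders were constructed from such quotients in \cite{KKL16,EK16}. Coboundary expanders over $\F_2$ were found for $d=2$ in \cite{CL23}, and for larger $d$ only recently \cite{Ope26}, by means of congruence subgroups, twin buildings and homological stability.

Random complexes with spectral or coboundary expansion are known as well \cite{LM06,MW09,GW16,LM15,LLR19,LMSY23}, but their vertex degrees grow like a power of the number of vertices. The elementary construction of \cite{HR26} has subpolynomial, but unbounded, degree. In bounded degree there are random complexes with the weaker \emph{geometric} overlap property \cite{FGL12}, combinatorial complexes on which random walks mix rapidly \cite{CLP20,LMY20,Gol21}, and random covers of a given algebraic expander \cite{Dik22}. Parzanchevski \cite[\S5]{Par13} asked for a model of random regular complexes which are high-dimensional expanders, even with regularity weakened to a bounded fluctuation of the degrees. The search for a random model has remained a central problem of the subject (see \cite{Lub18,BDM24}).

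In this paper we construct such a model, for all three notions at once.

\begin{defn}\label{def:model}
Let $p$ be a prime, $A=\F_p^{\ell}$ and $\Omega=A^m$. An \emph{arc} is a pair $(i,j)$ of distinct elements of $[m]=\{1,\dots,m\}$, called its \emph{target} and its \emph{control}. A \emph{Feistel system} $f$ consists of a function $f_{ij}:A\to\Hom(\F_p^{13},A)$ for every arc. The group $U_{ij}=\F_p^{13}$ acts on $\Omega$: an element $u$ changes only the $i$-th coordinate, by
\[
x_i\longmapsto x_i+f_{ij}(x_j)(u).
\]
Let $\cP$ be the set of pairs $(I,J)$ of disjoint nonempty subsets of $[m]$, together with $(\varnothing,\varnothing)$, ordered by inclusion. For $\pi=(I,J)\in\cP$ the actions of the $U_{ij}$ with $i\in I$, $j\in J$ commute, so that their direct product $U_\pi$ acts on $\Omega$. The \emph{Feistel complex} $X_f$ has a vertex $(\pi,O)$ for every $\pi\in\cP$ and every orbit $O$ of $U_\pi$. Its cells are the chains
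\[
(\pi_0,O_0),\dots,(\pi_k,O_k),\qquad \pi_0<\dots<\pi_k,\quad O_0\subseteq\dots\subseteq O_k.
\]
In the \emph{random} Feistel complex, all the values $f_{ij}(a)$ are chosen uniformly and independently.
\end{defn}

\begin{example*}
For $m=2$, the complex $X_f$ is a graph. It joins every point $(x_1,x_2)$ to its orbit under the maps $x_1\mapsto x_1+f_{12}(x_2)(u)$, and to its orbit under the maps $x_2\mapsto x_2+f_{21}(x_1)(u)$. These maps are the rounds of a Feistel cipher \cite{LR88}. For larger $m$ many of the rounds commute, and the higher cells record this.
\end{example*}

A cell of $X_f$ is determined by a chain in $\cP$ and a point of $O_0$, and the maximal chains of $\cP$ have $m$ elements. Hence $X_f$ is pure of dimension $m-1$, has between $p^{\ell m}$ and $3^mp^{\ell m}$ vertices, and each vertex lies in at most $D=D(p,m)$ cells, whatever $\ell$ and $f$ are. Our main result is the following.

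\begin{thm}\label{thm:main}
Let $d\geq1$, let $p$ be a prime, and put $m=6(2^{d+1}+2d)$. There is $\eta=\eta(p,d)>0$ such that, with probability tending to one as $\ell\to\infty$, the $d$-skeleton $X$ of the random Feistel complex satisfies:
\begin{enumerate}
\item $\lambda_k(X)\geq\eta$ for all $0\leq k<d$;
\item $h^k(X;G)\geq\eta$ for all $0\leq k<d$ and every $\Z[1/p]$-module $G$;
\item if $p$ is odd, the topological overlap of $X$ is at least $\eta$.
\end{enumerate}
\end{thm}

For $p=3$, part (2) includes $G=\F_2$ and $G=\R$. In particular, we obtain a new and elementary proof of the existence of bounded-degree topological expanders \cite{EK16} and coboundary expanders \cite{Ope26} in every dimension. We stress that the theorem provides a spectral \emph{gap}. It does not assert that the spectrum is tightly concentrated, or that the links are excellent expanders, and for this local notion of expansion we leave the problem open (see \S\ref{sec:questions}).

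Randomness enters the proof only through a condition on three coordinates at a time. For an arc $\alpha$, let $e_\alpha$ be the identity minus the average over $U_\alpha$, and let $\E_i$ denote averaging over the $i$-th coordinate. We call $f$ \emph{mixing} if for all distinct $i,j,j'$ and all $h:\Omega\to\R$,
\begin{equation}\label{eq:mixing}
\|h-\E_ih\|_2^2\leq50\left(\|e_{ij}h\|_2^2+\|e_{ij'}h\|_2^2+\|e_{jj'}h\|_2^2+\|e_{j'j}h\|_2^2\right).
\end{equation}
Theorem \ref{thm:main} then splits into a probabilistic statement and a deterministic one.

\begin{lem}\label{lem:random}
For fixed $p$ and $m$, a random Feistel system is mixing with probability tending to one as $\ell\to\infty$.
\end{lem}

\begin{thm}\label{thm:det}
With $d,p,m$ as in Theorem \ref{thm:main}, there is $\eta(p,d)>0$ such that (1) and (2) hold for every mixing Feistel system.
\end{thm}

The core of the argument is the Product Lemma (Lemma \ref{lem:product}). Two commuting transitive permutation groups can be arbitrary, but three of them must be abelian, and abelian groups do not give expanders of bounded degree. Feistel maps avoid this obstacle. One coordinate can be translated under the control of many disjoint sets of other coordinates, and this produces any number of commuting groups, each with a spectral gap \emph{along that coordinate}. The Product Lemma shows that their product has no cohomology of low degree, in a quantitative sense, with coefficients in functions which oscillate along that coordinate. As every coordinate can play this role, a homological argument then removes all the cohomology.

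Several ingredients have predecessors. Expansion along an abelian fibre is tested one character at a time, as in \cite{ALW01}. Triangular maps given by polynomials were used in \cite{CK23} to construct groups with property (T). The complex $X_f$ is modelled on the Davis realization of a right-angled building \cite{Dav98}, and computing cohomology through averaging idempotents is in the spirit of \cite{DJ02}. Treating small cochains first is the strategy of \cite{KKL16,EK16}, although we do not use their local-to-global theorems. Encoding uniform inequalities as the vanishing of cohomology with large coefficients is a device used in \cite{BS24}.

The cohomological language is set up in \S\ref{sec:cohomology}, and Lemma \ref{lem:random} and Theorem \ref{thm:det} are proved in \S\ref{sec:main}. In \S\ref{sec:applications} we deduce the overlap property and show that the expansion can be certified efficiently. Open problems are collected in \S\ref{sec:questions}.

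\section{Cohomology of Feistel complexes}\label{sec:cohomology}

From now on $p$, $d$ and $m$ are as in Theorem \ref{thm:main}. The letter $C$ denotes positive constants which depend only on $p$ and $d$, and may change from line to line. ``Bounded'' means bounded by such a constant.

Let $\cS$ be the set of all arcs. Two arcs are \emph{compatible} if the target of neither is the control of the other. In this case their groups commute on $\Omega$. For $S\subseteq\cS$, an \emph{$S$-module} is a $\Z[1/p]$-module with an action of $U_\alpha$ for every $\alpha\in S$, such that the actions of compatible arcs commute. On such a module
\[
e_\alpha=1-\frac1{|U_\alpha|}\sum_{u\in U_\alpha}u
\]
is an idempotent, and $(u-1)e_\alpha=u-1$ for $u\in U_\alpha$. A \emph{face} of $S$ is a set $\sigma\subseteq S$ of pairwise compatible arcs, and we put $e_\sigma=\prod_{\alpha\in\sigma}e_\alpha$.

The \emph{Koszul complex} of an $S$-module $M$ is
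\[
K^k(S;M)=\bigoplus_{|\sigma|=k}e_\sigma M,\qquad
(\delta c)(\alpha_0,\dots,\alpha_k)=\sum_{a=0}^k(-1)^ae_{\alpha_a}c(\alpha_0,\dots,\widehat{\alpha_a},\dots,\alpha_k).
\]
Here $\sigma$ runs over the faces of $S$, and cochains are regarded as alternating functions of ordered faces. Thus $K^0=M$ and $K^{-1}=0$. We write $H^k(S;M)$ for the cohomology. For $\alpha\in S$, let $S_\alpha$ consist of the other arcs of $S$ which are compatible with $\alpha$. The kernel of the restriction $K^*(S;M)\to K^*(S\setminus\{\alpha\};M)$ is $K^{*-1}(S_\alpha;e_\alpha M)$, up to the sign of $\delta$. This gives an exact sequence
\begin{equation}\label{eq:les}
H^{k-1}(S_\alpha;e_\alpha M)\longrightarrow H^k(S;M)\longrightarrow H^k(S\setminus\{\alpha\};M).
\end{equation}

For an $\cS$-module $M$ we also consider the complex
\[
C^k(M)=\bigoplus_{\pi_0<\dots<\pi_k}M^{U_{\pi_0}},
\]
where $M^{U}$ denotes the invariants, with the usual alternating sum as its coboundary. For $M=G^\Omega$ this is exactly the simplicial cochain complex of $X_f$ with coefficients in $G$.

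\begin{lem}\label{lem:compare}
For every $\cS$-module $M$, the cohomology of $C^*(M)$ is isomorphic to $H^*(\cS;M)$.
\end{lem}

\begin{proof}
For $\pi=(I,J)$ let $S(\pi)=I\times J$. Consider the double complex
\[
B^{a,b}=\bigoplus_{\pi_0<\dots<\pi_a}K^b(S(\pi_0);M),
\]
in which the face map that omits $\pi_0$ uses the restriction from $S(\pi_1)$ to $S(\pi_0)$.

The idempotents $e_\alpha$, $\alpha\in S(\pi)$, commute, so they split $M$ into summands on which each of them is $0$ or $1$. On a summand where some $e_\alpha$ equals $1$, the complex $K^*(S(\pi);\cdot)$ is the augmented cochain complex of a nonempty simplex, and so it is exact. The remaining summand is $M^{U_\pi}$. Hence the cohomology in the $b$-direction is $C^a(M)$, concentrated in $b=0$.

In the $a$-direction the complex splits according to the faces $\sigma$ of $\cS$. The part belonging to $\sigma$ is the cochain complex of the poset $\{\pi:\sigma\subseteq S(\pi)\}$ with constant coefficients $e_\sigma M$. This poset has a least element, given by the targets and the controls of $\sigma$, so it is contractible. Hence the cohomology in the $a$-direction is $K^b(\cS;M)$, concentrated in $a=0$. Both complexes therefore compute the total cohomology.
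\end{proof}

\subsection{Norms}\label{sub:norms}

We treat two cases in parallel. In the \emph{Euclidean case}, functions on a finite set are real, and $\|h\|=(\E h^2)^{1/2}$. The squared norm of a cochain is the sum of the squared norms of its components. In the \emph{Hamming case}, functions take values in a $\Z[1/p]$-module $G$, and $\|h\|$ is the density of $\supp h$. The support of a cochain is the union of the supports of its components, and its norm is the density of this set. We also write $\|Z\|$ for the density of a set $Z$. In both cases $[c]$ denotes the distance from a cochain $c$ to the coboundaries.

Fix one of the two cases, a sequence of mixing Feistel systems on sets $\Omega_\nu$, a sequence of positive numbers $\varepsilon_\nu$, and, in the Hamming case, a sequence of $\Z[1/p]$-modules $G_\nu$. Put
\begin{equation}\label{eq:M}
\bM=\left\{(h_\nu)_\nu\ :\ h_\nu\text{ is a function on }\Omega_\nu,\quad\sup_\nu\|h_\nu\|/\varepsilon_\nu<\infty\right\}.
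\end{equation}
This is an $\cS$-module. We shall prove that its cohomology vanishes, and since the sequences are arbitrary, this will give uniform inequalities.

\subsection{Blocks and fans}

For a three-element set $T\subseteq[m]$ and $i\notin T$, the \emph{block} with \emph{apex} $i$ and \emph{triple} $T$ consists of the nine arcs with control in $T$ and target in $T\cup\{i\}$. A \emph{fan} at $i$ is a collection of blocks with apex $i$ and pairwise disjoint triples. We identify it with the union of its blocks. Arcs from different blocks of a fan are compatible.

Suppose that $f$ is mixing, let $R$ be a nonempty fan, and let $W$ be the set of coordinates which occur in it. For a real function $h$ on $A^W$, the inequality $\|h-\E h\|^2\leq\sum_{i\in W}\|h-\E_ih\|^2$ and \eqref{eq:mixing} give
\[
\|h-\E h\|^2\leq C\sum_{\alpha\in R}\|e_\alpha h\|^2.
\]
Thus the positive semidefinite operator $P_R=1-|R|^{-1}\sum_{\alpha\in R}e_\alpha$ satisfies
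\begin{equation}\label{eq:walk}
\|P_R^s-\E\|\leq\theta^s\qquad(s\geq1),
\end{equation}
for some $\theta=\theta(p,d)<1$. Let $v,v'$ be independent uniform points of $A^W$, and let $u$ run over $\bigcup_{\alpha\in R}U_\alpha$. Summing the spectral gap inequality over the indicators of the level sets of an arbitrary function $\phi$ on $A^W$, we get
\begin{equation}\label{eq:partition}
\Pr[\phi(v)\neq\phi(v')]\leq C\sum_u\Pr[\phi(v)\neq\phi(uv)].
\end{equation}
If $\phi$ is real, applying this to $\one_{\{\phi>\tau\}}$ and integrating over $\tau$ gives
\begin{equation}\label{eq:poincare}
\E|\phi-\E\phi|\leq C\sum_u\E|\phi(v)-\phi(uv)|.
\end{equation}

\section{The main theorems}\label{sec:main}

\subsection{Random systems are mixing}

\begin{proof}[Proof of Lemma \ref{lem:random}]
There are boundedly many triples $i,j,j'$, so we fix one. The other coordinates play no role, and we write $(z,x,y)=(x_i,x_j,x_{j'})$. Put $q=|A|=p^\ell$. Fix a subspace $\F_p^5\leq\F_p^{13}$, and let $V_y$ and $V'_x$ be its images under $f_{jj'}(y)$ and $f_{j'j}(x)$, respectively. Call the sets $(x+V_y)\times\{y\}$ \emph{rows} and the sets $\{x\}\times(y+V'_x)$ \emph{columns}. The rows partition $A^2$, and so do the columns. A \emph{line} is a row or a column. With probability $1-o(1)$ the following hold.

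(a) \emph{Every line has at least $p^4$ points.} Indeed, a random linear map $\F_p^5\to A$ has a kernel of dimension at least two with probability at most $p^{10}q^{-2}$, and there are $2q$ maps.

(b) \emph{There are no nonempty sets $P,Q\subseteq A$ of size at most $4\ell$ such that $|V_y\cap(P-P)|>p^2$ for all $y\in Q$ and $|V'_x\cap(Q-Q)|>p^2$ for all $x\in P$.} By symmetry suppose that $|P|\leq|Q|=s$. There are at most $q^{2s}$ such pairs. For each $y\in Q$, the map $f_{jj'}(y)$ has to send three linearly independent vectors of $\F_p^5$ into $P-P$. This has probability at most $p^{15}(16\ell^2/q)^3$, independently for different $y$. Finally, $\sum_{s\geq1}\left(p^{15}(16\ell^2)^3/q\right)^s=o(1)$.

Fix $f_{jj'}$ and $f_{j'j}$ satisfying (a) and (b). For a nonzero linear functional $\chi$ on $A$, let
\[
Z_\chi=\{x:\chi\circ f_{ij}(x)=0\}\times\{y:\chi\circ f_{ij'}(y)=0\}.
\]
A \emph{core} is a nonempty subset of $A^2$ which meets every line either in no points or in more than $p^2$ points. We claim that with probability $1-o(1)$ no $Z_\chi$ contains a core.

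Given a core, we grow a subset of it from a single point. Suppose that the current subset has fewer than $4\ell$ points, and let $P,Q$ be its two projections. By (b), one of its points lies on a line which contains a point of the core outside $P\times Q$, and we add that point. We end with a set of $4\ell$ points for which $|P|+|Q|\geq4\ell$, and which is connected in the graph joining collinear points. This graph has degree at most $2p^5\leq p^6$. A connected set of size $4\ell$ is traced by a walk of length at most $8\ell$, so there are at most $q^2p^{48\ell}$ such sets. Each of them with $|P|+|Q|\geq4\ell$ lies in $Z_\chi$ with probability at most $p^{-13\cdot4\ell}$. Summing over the sets and over $\chi$ gives at most $q^3p^{-4\ell}=1/q$, which proves the claim.

If $Z_\chi$ contains no core, we can exhaust it by repeatedly removing its intersection with a line that contains at most $p^2$ of the remaining points. This gives a partition $Z_\chi=B\sqcup B'$, where $B$ has at most $p^2$ points in every row and $B'$ has at most $p^2$ points in every column. Let $\Pi,\Pi'$ be the averages over rows and over columns, and let $h:A^2\to\mathbb{C}$. By (a), both $\|\one_B\Pi h\|_2^2$ and $\|\one_{B'}\Pi'h\|_2^2$ are at most $\frac14\|h\|_2^2$. Moreover $\|h-\Pi h\|_2\leq\|e_{jj'}h\|_2$, since $h-e_{jj'}h$ is constant on rows, and similarly for $\Pi'$. Therefore
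\[
\|\one_{Z_\chi}h\|_2\leq\tfrac1{\sqrt2}\|h\|_2+\|e_{jj'}h\|_2+\|e_{j'j}h\|_2.
\]
Now let $H(z,x,y)=\omega^{\chi(z)}h(x,y)$, where $\omega$ is a primitive $p$-th root of unity. On such functions $e_{ij}$ is multiplication by the indicator of $\chi\circ f_{ij}(x)\neq0$, and similarly for $e_{ij'}$. Thus $\|h-\one_{Z_\chi}h\|_2\leq\|e_{ij}H\|_2+\|e_{ij'}H\|_2$, and
\[
\left(1-\tfrac1{\sqrt2}\right)\|H\|_2\leq\|e_{ij}H\|_2+\|e_{ij'}H\|_2+\|e_{jj'}H\|_2+\|e_{j'j}H\|_2.
\]
All four idempotents respect the Fourier decomposition in $z$. Squaring, using $4(1-1/\sqrt2)^{-2}<50$, and summing over $\chi\neq0$ we obtain \eqref{eq:mixing}.
\end{proof}

\subsection{The Product Lemma}

In the rest of this section all Feistel systems are mixing.

\begin{lem}[Product Lemma]\label{lem:product}
Let $0\leq k\leq d$, let $S$ be a fan at $i$ with at least $2^{k+1}-1$ blocks, and let $W$ be its set of coordinates. Let $V\leq A$ be a subspace of dimension at most $d+13$, acting on $A^W$ by translation of the $i$-th coordinate. Let $N$ be the $S$-module of functions on $A^W$ whose sum over every $V$-orbit is zero. Then, in both the Euclidean and the Hamming case,
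\[
[c]\leq C\|\delta c\|\qquad\text{for all }c\in K^k(S;N).
\]
\end{lem}

\begin{proof}[Proof in the Euclidean case]
Write $\delta=\sum_a\delta_a$, where $\delta_a$ adds an arc from the $a$-th block. Idempotents from different blocks commute, so $\delta_a$ anticommutes with $\delta_b$ and with $\delta_b^*$ for $a\neq b$. Hence $\delta\delta^*+\delta^*\delta=\sum_a\Delta_a$, where $\Delta_a=\delta_a\delta_a^*+\delta_a^*\delta_a\geq0$. Every $\Delta_a$ preserves the decomposition of $K^k$ according to the number of arcs taken from each block. There are more than $k$ blocks, so in each summand some block $a$ contributes no arcs. On this summand $\Delta_a$ acts on every component as the sum of the $e_\alpha$ of that block. Since $\E_i$ vanishes on $N$, this sum is at least $\frac1{50}$ by \eqref{eq:mixing}. Thus $\|\delta c\|^2\geq\frac1{50}\|c\|^2$ whenever $c$ is orthogonal to the coboundaries.
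\end{proof}

The Hamming case requires some preparation. Split the blocks of $S$ into two fans $R,R'$, and accordingly write $A^W=A\times Y\times Y'$. Then $K^k(S;N)=\bigoplus_{a+b=k}K^{a,b}$, where $a$ and $b$ count the arcs from $R$ and from $R'$, and $\delta=\delta_R+\delta_{R'}$. For a $k$-cochain $c$ we write $c_R=c^{k,0}$ and $c_{R'}=c^{0,k}$.

Call the sets $A\times Y\times\{y'\}$ \emph{slices}, and let $\|\cdot\|_{y'}$ be the density of the support within a slice. The arcs of $R$ preserve every slice, so $K^*(R;N)$ is a direct sum, over the slices, of copies of the complex which the lemma attaches to $R$. The arcs of $R'$ permute the slices, by maps which commute with the action of $R$. Let $\phi(y')$ be the distance from $c_R$ to the $\delta_R$-coboundaries within the slice $y'$. The distance in all of $K^k(R;N)$ is then
\[
[c_R]_R=\E\phi\leq[c].
\]
For $\alpha\in R'$ we have $(\delta c)(\alpha,\cdot)=e_\alpha c_R-\delta_R\,c(\alpha,\cdot)$. Multiplying by $u-1$ gives
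\begin{equation}\label{eq:homotopy}
[(u-1)c_R]_R\leq2\|\delta c\|\qquad(u\in U_\alpha,\ \alpha\in R').
\end{equation}

\begin{lem}\label{lem:spread}
Suppose that the Hamming case of the Product Lemma holds for $R$ in all degrees less than $k$. Then every $c\in K^k(S;N)$ differs by a coboundary from a cochain $\tilde c$ with
\begin{equation}\label{eq:spread}
\|\tilde c\|_{y'}\leq C\sum_{y''}\left(\phi(y'')+\|\delta c\|_{y''}\right)\qquad(y'\in Y'),
\end{equation}
where $y''$ runs over a ball of bounded radius around $y'$ in the Schreier graph of $R'$ on $Y'$. In particular,
\begin{equation}\label{eq:extend}
[c]\leq C\left([c_R]_R+\|\delta c\|\right).
\end{equation}
\end{lem}

\begin{proof}
Say that a cochain is \emph{controlled} if it satisfies a bound of the form \eqref{eq:spread}. This property is preserved by sums, by $\delta_{R'}$, and by the $e_\tau$ for faces $\tau$ of $R'$, at the cost of enlarging $C$ and the radius.

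Subtracting the coboundary of an element of $K^{k-1,0}$, chosen slice by slice, we arrange that $\|c_R\|_{y'}=\phi(y')$. Suppose that $a<k$, and that $c^{k,0},\dots,c^{a+1,k-a-1}$ are controlled. Then so is
\[
\delta_Rc^{a,k-a}=(\delta c)^{a+1,k-a}-\delta_{R'}c^{a+1,k-a-1}.
\]
For each face $\tau$ of $R'$ of size $k-a$, the component $c_\tau=c(\cdot,\tau)$ lies in $K^a(R;N)$. Applying the hypothesis in every slice, we find $b_\tau\in K^{a-1}(R;N)$ such that $c_\tau-\delta_Rb_\tau$ is controlled. Then $c_\tau-\delta_Re_\tau b_\tau=e_\tau(c_\tau-\delta_Rb_\tau)$ is controlled as well. The $e_\tau b_\tau$ form an element $b$ of $K^{a-1,k-a}$, which is zero if $a=0$. Replacing $c$ by $c-\delta b$ makes $c^{a,k-a}$ controlled, and changes neither the previous components nor $\delta c$. Continuing down to $a=0$ gives \eqref{eq:spread}, and averaging over $y'$ gives \eqref{eq:extend}.
\end{proof}

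\begin{proof}[Proof of the Product Lemma in the Hamming case]
We use induction on $k$. By \eqref{eq:extend} it suffices to treat exactly $2^{k+1}-1$ blocks, since in a larger fan we can take these as $R$ and use $[c_R]_R\leq C\|\delta_Rc_R\|\leq C\|\delta c\|$.

Let $k=0$, with one block, and let $h\in N$. Since $\|(u-1)h\|\leq2\|e_\alpha h\|$ for $u\in U_\alpha$, \eqref{eq:partition} gives $\Pr[h(v)\neq h(v')]\leq C\|\delta h\|$. We have $|V|h(v)=\sum_{a\in V}(h(v)-h(v+a))$, and $|V|$ is invertible on $G$. Hence $\|h\|\leq2|V|\Pr[h(v)\neq h(v')]\leq C\|\delta h\|$.

Now let $k\geq1$ and $\rho=2^k-1$. The lemma holds in degrees less than $k$ for all fans with at least $\rho$ blocks, and we have to prove it in degree $k$ for $2\rho+1$ blocks.

\medskip
\noindent\emph{Step 1: small cochains.} We show that there are $\mu,C_1>0$, depending only on $p$ and $d$, such that for a fan with $2\rho$ blocks
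\begin{equation}\label{eq:small}
[c]\leq\mu\quad\Longrightarrow\quad[c]\leq C_1\|\delta c\|.
\end{equation}
The idea is that $c_{R'}$ is almost cohomologous to a translate of itself with nearly disjoint support, and that cutting off the primitive of the difference gives a much smaller representative.

Split the fan into $R$ and $R'$ with $\rho$ blocks each, and put $\xi=[c]$, $\zeta=\|\delta c\|$. By \eqref{eq:homotopy}, $\E|\phi(uy')-\phi(y')|\leq2\zeta$ for $u\in U_\alpha$, $\alpha\in R'$. By \eqref{eq:poincare}, $\E|\phi-\E\phi|\leq C\zeta$, and we know that $\E\phi\leq\xi$. By Lemma \ref{lem:spread} we may therefore assume that
\begin{equation}\label{eq:even}
\|c\|_{y'}\leq C\xi+\psi(y'),\qquad\text{where }\psi\geq0\text{ and }\E\psi\leq C\zeta.
\end{equation}
Put $w=c_{R'}$ and $Z=\supp w$, so that $\|Z\|\leq C(\xi+\zeta)$.

Let $g$ be a product of $s$ elements of $\bigcup_{\alpha\in R}U_\alpha$. Using \eqref{eq:homotopy} with $R$ and $R'$ exchanged, and telescoping, we can write
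\[
gw-w=\delta_{R'}b+w',\qquad b\in K^{k-1}(R';N),\quad\|w'\|\leq2s\zeta.
\]
By the induction hypothesis for $R'$ in degree $k-1$, applied separately for each $y\in Y$, we can choose $b$ with
\[
\|b\|\leq C\|\delta_{R'}b\|\leq C(\xi+s\zeta).
\]
It is essential that this $C$ does not depend on $s$.

Join two points of $A^W$ if they differ by an element of $V$ or of some $U_\alpha$ with $\alpha\in R'$. This graph has bounded degree, and we write $B_a$ for the $a$-neighbourhood of a set $B$ in it. Let $e_V$ be the identity minus the average over $V$, put $\kappa=k+1$, and fix an integer $L\geq1$. For $1\leq a\leq L$ define $b_a\in K^{k-1}(R';N)$ by
\[
b_a(\sigma)=e_\sigma e_V\left(\one_{Z_{(2a-1)\kappa}}\cdot b(\sigma)\right).
\]
We have $e_\sigma e_Vb(\sigma)=b(\sigma)$, and the value of $\delta_{R'}b_a$ at a point depends only on the values of $\one_{Z_{(2a-1)\kappa}}\cdot b$ within distance $\kappa$ of that point. Hence $w+\delta_{R'}b_a$ equals $gw-w'$ on $Z_{(2a-2)\kappa}$, and vanishes outside $Z_{2a\kappa}$. On the shell $Z_{2a\kappa}\setminus Z_{(2a-2)\kappa}$ it is supported in $(\supp b)_\kappa$. The $L$ shells are disjoint, so one of them meets $(\supp b)_\kappa$ in density at most $C\|b\|/L$. Consequently
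\begin{equation}\label{eq:cutoff}
[w]_{R'}\leq\|Z_{2L\kappa}\cap gZ\|+2s\zeta+\frac{C(\xi+s\zeta)}L.
\end{equation}

Now choose the $s$ factors of $g$ independently, each by picking a uniform $\alpha\in R$ and a uniform element of $U_\alpha$. We apply \eqref{eq:walk} in every slice, where by \eqref{eq:even} the mean of $\one_Z$ is at most $C\xi+\psi(y')$. Since $\|Z\|\leq\|Z_{2L\kappa}\|\leq C_L(\xi+\zeta)$, where subscripts indicate additional dependence of a constant, we get
\[
\E_g\|Z_{2L\kappa}\cap gZ\|=\left\langle\one_{Z_{2L\kappa}},P_R^s\one_Z\right\rangle
\leq(C\xi+\theta^s)\|Z_{2L\kappa}\|+\E\psi
\leq C_L(\xi+\theta^s)(\xi+\zeta)+C\zeta.
\]
By \eqref{eq:extend} with $R$ and $R'$ exchanged, $\xi\leq C([w]_{R'}+\zeta)$. Averaging \eqref{eq:cutoff} over $g$, and using $\xi\leq1$, we arrive at
\[
\xi\leq\left(\frac CL+C_L\theta^s+C_L\xi\right)\xi+C_{L,s}\,\zeta.
\]
Choose first $L$, then $s$, and then $\mu$, so that the bracket is at most $\frac12$ for $\xi\leq\mu$. This proves \eqref{eq:small}.

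\medskip
\noindent\emph{Step 2: all cochains.} Let $S=R\cup R'$, where now $R$ has $2\rho$ blocks and $R'$ is a single block. Let $c\in K^k(S;N)$ and $\zeta=\|\delta c\|$. For $v=(a,y')\in A\times Y'$, define a cochain $w_v$ of the fan $R$, with values in functions on $A\times Y$, by
\[
w_v(z,y)=c_R(z+a,y,y').
\]
Put $\beta(v)=\|\delta w_v\|$, so that $\E\beta\leq\zeta$. The block $R'$ acts on $A\times Y'$, and \eqref{eq:homotopy} says that
\begin{equation}\label{eq:edges}
\E[w_{uv}-w_v]\leq2\zeta\qquad(u\in U_\alpha,\ \alpha\in R').
\end{equation}
Call $v$ \emph{good} if $C_1\beta(v)\leq\mu/4$. For good $v,v'$, \eqref{eq:small} shows that
\begin{equation}\label{eq:gap}
[w_v-w_{v'}]\leq\mu\quad\Longrightarrow\quad[w_v-w_{v'}]\leq C_1\left(\beta(v)+\beta(v')\right)\leq\mu/2.
\end{equation}
Hence $[w_v-w_{v'}]\leq\mu$ is an equivalence relation on the good points. Partition $A\times Y'$ into its classes and the remaining singletons. By Markov's inequality and \eqref{eq:edges}, the points $v$ and $uv$ lie in different parts with probability at most $C\zeta$. By \eqref{eq:partition}, the same is true for two independent points $v,v'$. Using \eqref{eq:gap} within the parts, and the trivial bound $1$ between them, we obtain $\E[w_v-w_{v'}]\leq C\zeta$.

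Finally, by the definition of $N$ we have $\sum_{a\in V}w_{v+a}=0$, that is, $|V|w_v=\sum_{a\in V}(w_v-w_{v+a})$. Multiplication by $|V|$ is invertible and preserves supports, so it preserves $[\,\cdot\,]$. Therefore
\[
[c_R]_R=\E[w_v]\leq\sum_{a\in V}\E[w_v-w_{v+a}]\leq2|V|\,\E[w_v-w_{v'}]\leq C\zeta,
\]
and \eqref{eq:extend} gives $[c]\leq C\zeta$.
\end{proof}

\subsection{From fans to the whole complex}

We return to the sequences of \S\ref{sub:norms}. Put $r_0=2^{d+1}-1$ and $r=r_0+2d$, so that $m=2(3r+3)$.

Let $F$ be a fan with at least $r_0$ blocks. Suppose that for every $\nu$ we are given a direct sum of modules $N$ as in the Product Lemma for $F$, with the norm obtained by averaging over the summands (averaging the squares, in the Euclidean case). Let $\bN$ be the module of sequences of norm $O(\varepsilon_\nu)$. Then
\begin{equation}\label{eq:fanvanish}
H^k(F;\bN)=0\qquad(0\leq k\leq d).
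\end{equation}
Indeed, in every summand, the Product Lemma in degree $k$ shows that a cocycle $z$ is a coboundary, and in degree $k-1$ it supplies a primitive of norm at most $C\|z\|$.

\begin{lem}\label{lem:enlarge}
Let $0\leq k\leq d$. Let $S$ be a set of arcs, none of which has control $i$, and suppose that $S$ contains a fan $F$ at $i$ with at least $r_0+2k$ blocks. Let $\bN$ be an $S$-module such that \eqref{eq:fanvanish} holds for every subfan of $F$ with at least $r_0$ blocks. Then $H^k(S;\bN)=0$.
\end{lem}

\begin{proof}
We use induction on $k$, and then on $|S|$. If $S=F$ there is nothing to prove. Otherwise take $\alpha\in S\setminus F$. Its control is not $i$, so $\alpha$ is compatible with every block whose triple avoids its two coordinates. Thus $S_\alpha$ contains all but at most two blocks of $F$. Over these blocks $e_\alpha\bN$ is a direct summand of $\bN$, so it inherits the hypothesis. By induction both outer terms of \eqref{eq:les} vanish, the left one trivially if $k=0$.
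\end{proof}

Split $[m]=I_1\sqcup I_2$ with $|I_1|=|I_2|=3r+3$, and let $S_{ab}$ be the set of arcs with target in $I_a$ and control in $I_b$. Let $S_1=S_{11}\cup S_{21}$ be the set of all arcs with control in $I_1$. Let $\bM_1\subseteq\bM$ consist of the sequences of functions which depend only on the coordinates in $I_1$.

\begin{lem}\label{lem:inject}
If $S_1\subseteq S\subseteq\cS$ and $k\leq d$, then the restriction $H^k(S;\bM)\to H^k(S_1;\bM)$ is injective.
\end{lem}

\begin{proof}
We remove the arcs of $S\setminus S_1$ one at a time. By \eqref{eq:les}, it suffices to show that $H^{k-1}(S_\alpha;e_\alpha\bM)=0$ for $\alpha=(i,j)\in S\setminus S_1$. No arc of $S_\alpha$ has control $i$. Choose $r$ disjoint triples in $I_1\setminus\{i,j\}$. The corresponding fan at $i$ lies in $S_1$, and hence in $S_\alpha$. Take a subfan, and fix all the coordinates which do not occur in it, $x_j$ among them. Then the image of $e_\alpha$ becomes the module $N$ of the Product Lemma, with $V$ the image of $f_{ij}(x_j)$. So \eqref{eq:fanvanish} holds for $e_\alpha\bM$, and Lemma \ref{lem:enlarge} applies.
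\end{proof}

\begin{lem}\label{lem:surject}
For $k\leq d$, the map $H^k(S_1;\bM_1)\to H^k(S_1;\bM)$ is onto.
\end{lem}

\begin{proof}
For $I\subseteq I_2$, let $\bM^I$ be the $S_1$-submodule of functions independent of the coordinates in $I$. It is enough to show that for $i\in I_2\setminus I$, every cocycle $z\in K^k(S_1;\bM^I)$ is cohomologous to one with values in $\bM^{I\cup\{i\}}$.

Let $\bD^n$ be defined as in \eqref{eq:M}, with functions $h(x';b_0,\dots,b_n)$, where $x'$ lists the coordinates outside $I\cup\{i\}$ and $b_0,\dots,b_n\in A$ are copies of the $i$-th coordinate. Arcs with target $i$ act by translating all the $b_a$ simultaneously, and arcs with target in $I$ act trivially. No arc of $S_1$ has its control in $I_2$, so this makes $\bD^n$ an $S_1$-module, with $\bD^0=\bM^I$. The simplicial coboundary $\partial$ in the variables $b_a$ gives a sequence of $S_1$-modules
\begin{equation}\label{eq:resolution}
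0\longrightarrow\bM^{I\cup\{i\}}\longrightarrow\bD^0\overset\partial\longrightarrow\bD^1\overset\partial\longrightarrow\cdots.
\end{equation}
It is exact: if $\partial h=0$ then $h=\partial\left(h(x';b,\cdot)\right)$ for every $b\in A$, and some choice of $b$ gives a primitive of norm at most $\|h\|$. It remains exact after applying $K^a(S_1;\cdot)$, since the $e_\sigma$ are idempotents.

For $n\geq1$, let $\bN^n\subseteq\bD^n$ be the submodule defined by
\[
\sum_{v\in V}h(x';b_0+v,\dots,b_n+v)=0,\qquad V=\operatorname{span}(b_1-b_0,\dots,b_n-b_0).
\]
We have $\partial\bD^0\subseteq\bN^1$. Also $\partial\bN^n\subseteq\bN^{n+1}$, since omitting one of the $b_a$ replaces $V$ by a subspace. Choose a fan at $i$ with $r$ triples in $I_1$. After fixing the differences $b_a-b_0$ and the coordinates outside a subfan, $\bN^n$ becomes the module $N$ of the Product Lemma. By \eqref{eq:fanvanish} and Lemma \ref{lem:enlarge},
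\[
H^a(S_1;\bN^n)=0\qquad(0\leq a\leq d,\quad1\leq n\leq d+1).
\]

Put $z_0=z$. Using this vanishing, we find successively $z_n\in K^{k-n}(S_1;\bN^n)$ with $\delta z_n=\partial z_{n-1}$, for $1\leq n\leq k$. At each stage $\partial z_n$ is a $\delta$-cocycle, because $\delta\partial z_n=\partial\partial z_{n-1}=0$. At the last stage $\partial z_k$ is a cocycle of degree $0$, so $\partial z_k=0$.

We now descend, constructing $y_n\in K^{k-n-1}(S_1;\bD^n)$ with $\partial(z_n-\delta y_n)=0$, starting from $y_k=0$. Given $y_n$ with $n\geq1$, use \eqref{eq:resolution} to write $z_n-\delta y_n=\partial y_{n-1}$. Then
\[
\partial(z_{n-1}-\delta y_{n-1})=\delta z_n-\delta(z_n-\delta y_n)=0.
\]
In the end $\partial(z-\delta y_0)=0$, which means that $z-\delta y_0$ takes values in $\bM^{I\cup\{i\}}$.
\end{proof}

\begin{prop}\label{prop:vanish}
$H^k(\cS;\bM)=0$ for $1\leq k\leq d$.
\end{prop}

\begin{proof}
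Let $z\in K^k(\cS;\bM)$ be a cocycle. By Lemma \ref{lem:surject}, its restriction to $S_1$ is cohomologous to a cocycle $z_1$ with values in $\bM_1$. Put $S'=S_1\cup S_{22}$. Then $\bM_1$ is an $S'$-submodule of $\bM$, and it is annihilated by $e_\alpha$ for every $\alpha$ with target in $I_2$. Hence
\begin{equation}\label{eq:same}
K^*(S';\bM_1)=K^*(S_1;\bM_1)=K^*(S_{11};\bM_1).
\end{equation}
So $z_1$ is also a cocycle on $S'$, and its restriction to $S_{22}$ is zero, as $k\geq1$. By Lemma \ref{lem:inject}, $z$ and $z_1$ are cohomologous on $S'$. It follows that the restriction of $z$ to $S_{22}$ is a coboundary.

Exchanging the roles of $I_1$ and $I_2$, the restriction of $z$ to $S_{11}$ is a coboundary too. Thus $z_1=\delta b$ on $S_{11}$, for some $b\in K^{k-1}(S_{11};\bM)$. Neither $z_1$ nor the arcs of $S_{11}$ involve the coordinates in $I_2$. For each $\nu$ we may therefore substitute constants for these coordinates in $b$, and some choice of the constants does not increase the norm. So we can take $b$ with values in $\bM_1$. By \eqref{eq:same}, $z_1$ is then a coboundary on $S_1$, and by Lemma \ref{lem:inject}, $z$ is a coboundary.
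\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
We claim that in both cases, for every mixing $f$ and $1\leq k\leq d$, every $k$-cocycle $z$ of $X_f$ has a primitive of norm at most $C\|z\|$. Here cochains of $X_f$ are viewed as elements of $C^*(G^\Omega)$ or $C^*(\R^\Omega)$. If the claim fails, then for some $k$ there are mixing systems $f_\nu$, coefficients $G_\nu$ and nonzero $k$-cocycles $z_\nu$, such that $z_\nu$ has no primitive of norm at most $\nu\|z_\nu\|$. Form $\bM$ with $\varepsilon_\nu=\|z_\nu\|$. Then $(z_\nu)$ is a cocycle in $C^k(\bM)$ which is not a coboundary. This contradicts Lemma \ref{lem:compare} and Proposition \ref{prop:vanish}.

Let $c$ be a $k$-cochain with $0\leq k<d$. By the claim, $\delta c=\delta b$ with $\|b\|\leq C\|\delta c\|$, and $c-b$ is a cocycle. If $k\geq1$, it is a coboundary, again by the claim. If $k=0$ it is constant, because \eqref{eq:mixing} implies that the groups $U_\alpha$ together act transitively on $\Omega$, so that $X_f$ is connected. Thus $c$ lies within $C\|\delta c\|$ of the coboundaries, a statement which involves only the $d$-skeleton.

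The orbits of the $U_\pi$ have bounded size, and $\cP$ has boundedly many chains. Hence, up to bounded factors, $|\Omega|$ times the Hamming norm of a cochain is the number of cells in its support, and $|\Omega|$ times its squared Euclidean norm is the sum of the squares of its values. The Euclidean case therefore gives (1), and the Hamming case gives (2).
\end{proof}

Together with Lemma \ref{lem:random}, this proves parts (1) and (2) of Theorem \ref{thm:main}.

\section{Applications}\label{sec:applications}

We use Gromov's overlap theorem \cite{Gro10} in the following form, which is a special case of \cite[Theorem 8]{DKW18}. Give the $\F_2$-valued $k$-cochains of a $d$-dimensional complex the norm $|\supp c|/|X^k|$, where $X^k$ is the set of $k$-cells.

\begin{thm*}[\cite{Gro10,DKW18}]
For every $d$ and $L$ there are $\varepsilon,\mu>0$ with the following property. Let $X$ be a finite $d$-dimensional complex whose reduced $\F_2$-cohomology vanishes in degrees less than $d$. Suppose that every coboundary $z$ of degree $1,\dots,d$ has a primitive of norm at most $L\|z\|$, and that every cell meets at most an $\varepsilon$-fraction of the $k$-cells, for each $k$. Then the topological overlap of $X$ is at least $\mu$.
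\end{thm*}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
If $p$ is odd then $\F_2$ is a $\Z[1/p]$-module. The complex $X$ is pure and of bounded degree, so the numbers $|X^k|$, $0\leq k\leq d$, agree up to bounded factors. Part (2) therefore gives the first two hypotheses, with $L$ bounded. Every cell meets boundedly many others, so the last hypothesis holds for large $\ell$.
\end{proof}

In \cite{Par13}, a complex is called a \emph{$(j,k_j,\varepsilon_j)$-expander} if $\varepsilon_j<1$ and the nontrivial spectrum of its $j$-th upper Laplacian lies in $[k_j(1-\varepsilon_j),k_j(1+\varepsilon_j)]$. In this language we obtain the following answer to the question quoted in the introduction.

\begin{prop}
There are $k_0>0$ and $\varepsilon_0<1$, depending only on $p$ and $d$, such that with probability tending to one the $d$-skeleton of the random Feistel complex is a $(j,k_0,\varepsilon_0)$-expander for every $0\leq j<d$. The degrees of its cells of dimension less than $d$ lie between $1$ and $D$.
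\end{prop}

\begin{proof}
By the Cauchy--Schwarz inequality, the $j$-th upper Laplacian has norm at most $(j+2)D$. By Theorem \ref{thm:main}(1), its nontrivial spectrum thus lies in $[\eta,(d+1)D]$. The degrees are positive since the complex is pure.
\end{proof}

\subsection{Certificates}

Coboundary expansion and topological overlap are defined by quantifying over all cochains or all maps. In our model they follow from a condition which is easy to check, and little randomness is needed to meet it.

\begin{prop}
Fix $d$ and an odd prime $p$, let $\ell$ be large, and put $n=|\Omega|$. There is an algorithm running in time polynomial in $n$ which uses $O(\log^2n)$ random bits, and either reports failure, with probability $o(1)$, or outputs a complex that is guaranteed to satisfy (1)--(3) of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
Every event estimated in the proof of Lemma \ref{lem:random} involves at most $4\ell$ values of each $f_{ij}$. So the lemma remains true if the $f_{ij}$ are independent of one another, and each has uniform, $4\ell$-wise independent values. Identify $A$ with the field of order $p^\ell$, and take for the thirteen components of each $f_{ij}$ independent random polynomials of degree less than $4\ell$. This requires $O(\ell^2)$ random elements of $\F_p$, which can be sampled from $O(\ell^2)$ bits up to an error $o(1)$ in total variation. Condition \eqref{eq:mixing} states that boundedly many rational symmetric matrices of size $|A|^3$ are positive semidefinite, and this can be tested in polynomial time. If it holds, Theorem \ref{thm:det} and the proof of Theorem \ref{thm:main}(3) apply.
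\end{proof}

\section{Questions}\label{sec:questions}

We close with some problems which our construction leaves open.

\medskip
$\bullet$\ \ The mixing lemma of \cite{Par13} is informative only when the $\varepsilon_j$ are small, and many applications require the links to be very good expanders. We prove neither for Feistel complexes. Is there a random model of bounded degree with these stronger properties?

\medskip
$\bullet$\ \ The averaging idempotents exclude coefficients on which $p$ is not invertible. Is there a random model of bounded degree which is simply connected, and expands over all abelian groups at once?

\medskip
$\bullet$\ \ A random Feistel complex on $n$ vertices is described by $\Theta(n^{1/m}\log n)$ bits, and a random regular graph by $\Theta(n\log n)$. Are there $n^{\Omega(n)}$ pairwise non-isomorphic two-dimensional expanders with $n$ vertices and bounded degree?

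\medskip
$\bullet$\ \ The number $m$ of coordinates is exponential in $d$, because the Hamming case of the Product Lemma doubles the number of blocks in each degree. Does Theorem \ref{thm:main} hold with $m$ linear in $d$, or even for the entire complex $X_f$?

\end{document}
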